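\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Central vanishing of Dedekind zeta functions]{Dedekind zeta functions at the central point: The least order of vanishing in extensions of given degree}
\author{Claude}
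\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R42, 11F72, 11M20}

\begin{abstract}
Let $F$ be a number field and $n\geq 2$. We prove that infinitely many $S_n$-extensions $E/F$ satisfy $\ord_{1/2}\zeta_E\leq\ord_{1/2}\zeta_F$. We also prove the opposite inequality for every extension of degree $n$, provided that the relevant zeta functions have no zeros in $(1/2,1)$. With the recently announced extended Riemann hypothesis, it follows that $\zeta_E/\zeta_F$ is finite and nonzero at $1/2$ for infinitely many $S_n$-extensions of any $F$, even when $\zeta_F(1/2)=0$. Both inequalities come from an exact summation formula whose dual side is a sum, over the partitions of $n$, of products of zeta functions indexed by hooks.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $E/F$ be an extension of number fields of degree $n$. The quotient $L(s,E/F)=\zeta_E(s)/\zeta_F(s)$ is an Artin $L$-function of degree $n-1$. There are two basic questions about its central value. The first asks whether it is finite, which is Dedekind's conjecture at $s=1/2$. The second asks whether it is nonzero for infinitely many \textit{$S_n$-extensions}, that is, extensions of degree $n$ whose Galois closure has group $S_n$.

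Armitage \cite{Arm} and Fr\"ohlich \cite{Fro} found fields $F$ with $\zeta_F(1/2)=0$. Over such a field, both questions concern exact orders of vanishing. In this paper we treat the two questions together, for every $F$ and every $n$.

\subsection{A brief review of earlier work}
The function $L(s,E/F)$ is entire if $E/F$ is Galois, by the theorem of Aramata and Brauer \cite{Bra}, and if its Galois closure is solvable \cite{Uch,Waa}. Jacquet and Zagier \cite{JZ} related this holomorphy to a trace formula weighted by an Eisenstein series. Yang \cite{Yang} extended their formula to $\GL_n$ and showed that Dedekind's conjecture follows from the holomorphy of adjoint $L$-functions. As for non-vanishing over $\Q$, the quadratic case follows from Jutila's first moment \cite{Jut}, and the cubic case is due to Shankar, S\"odergren and Templier \cite{SST}.

Several preprints of 2026 bear on these questions. Liu \cite{Liu} obtained a zero-free half-plane for all Dedekind zeta functions. Theorem 1.1 of \cite{ERH} states the extended Riemann hypothesis: every zero of a Dedekind zeta function with $0<\Re s<1$ has real part $1/2$. Proofs of Artin holomorphy are announced in \cite{AH}. Our theorems do not depend on these preprints, and we use \cite{ERH} only to supply the hypothesis of Corollary \ref{cor}.

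\subsection{Main Theorem: the least order of vanishing}
\begin{theorem}[Theorems \ref{thm:upper} and \ref{thm:lower}]\label{intro:main}
Let $F$ be a number field and $n\geq2$.
\begin{enumerate}
\item Let $0<\Re s_0<1$. There are infinitely many $S_n$-extensions $E/F$ with
\[
\ord_{s_0}\zeta_E\leq\ord_{s_0}\zeta_F.
\]
Their completions may be prescribed at finitely many finite places of $F$.
\item Suppose that $\zeta_E$ has no zero in the interval $(1/2,1)$ whenever $[E:F]\leq n$. Then every extension $E/F$ of degree $n$ satisfies
\[
\ord_{1/2}\zeta_E\geq\ord_{1/2}\zeta_F.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Assume the extended Riemann hypothesis, as stated in \cite{ERH}. For every number field $F$ and every $n\geq 2$, the least value of $\ord_{1/2}\zeta_E$ over the extensions $E/F$ of degree $n$ is $\ord_{1/2}\zeta_F$. Moreover, $0<L(1/2,E/F)<\infty$ for infinitely many $S_n$-extensions with prescribed completions at finitely many finite places.
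\end{corollary}

The sign in the corollary holds because both zeta functions are negative on $(1/2,1)$.

Part (2) is also a consequence of Artin's holomorphy conjecture. If that conjecture is established in full in \cite{AH}, then part (2) is an independent proof of a known statement, using only the absence of real zeros. Our argument gives no lower bound at non-real zeros of $\zeta_F$. Holomorphy does not give part (1), the non-vanishing in Corollary \ref{cor}, or the formula \eqref{intro:formula} below.

\subsection{The strategy of the proof}
To a monic separable $f\in F[t]$ of degree $n$ we attach an integral $Z_f(s)$. It equals the zeta function of $F[t]/(f)$ times finitely many local factors, and these factors can be made nonnegative for real $s>0$. For suitable test functions we prove in Theorem \ref{thm:formula} that
\begin{equation}\label{intro:formula}
\sum_f Z_f(s)=\sum_{\lambda\vdash n}C_\lambda(s)\prod_{\square\in\lambda}\Lambda_F\big(h(\square)s-a(\square)\big).
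\end{equation}
Here $\Lambda_F$ is the completed zeta function, $h$ and $a$ are the hook and arm lengths, and $C_\lambda$ is entire. Part (1) follows by isolating the one-column partition. For part (2), we show that every term on the right vanishes at $1/2$ to order at least $\ord_{1/2}\zeta_F-1$. On the left there is no cancellation, because the leading Taylor coefficients have the same sign. Since all central orders are even, this suffices.

For $n=2$, formula \eqref{intro:formula} is close to the identities of Zagier \cite{Zag}. The integrals $Z_f$ are Lie algebra versions of the regular terms in \cite{JZ,Yang}, and for standard local data their factors are Yun's zeta functions of orders \cite{Yun}. Hook products of zeta functions of a curve occur in the counting of Higgs bundles \cite{Mel}.

The proof of \eqref{intro:formula} has three steps. We first apply Poisson summation repeatedly, adding one row of $\lambda$ at a time. We then deform each resulting integral to an integral over a torus. This step adapts root exchange \cite{GRS}, in the one-parameter form of \cite{GGS}. Finally, we evaluate the local factors by the toggles of \cite{Pak,NZ}, and we control their poles by castling transforms \cite{SK}.

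\section{Notation and Preliminaries}
Let $\A$ be the ring of adeles of $F$, and let $\psi$ be the standard character of $F\backslash\A$.
\begin{itemize}
\item Adelic vector spaces and unipotent groups carry the measures for which the rational points have covolume one. The measure on $F_v$ is self-dual.
\item The \textit{standard function} on $F_v^N$ is $1_{\mathcal O_v^N}$ if $v$ is finite, and $\exp(-\pi[F_v:\R]\sum z_i\bar z_i)$ otherwise. It is self-dual unless $v$ is a finite place ramified over $\Q$.
\item We write $\Lambda_F(s)=\prod_v\zeta_v(s)$, including the gamma factors. Its only poles are simple, at $0$ and $1$, and its zeros lie in $0<\Re s<1$. By the functional equation, $\ord_{1/2}\zeta_F$ is even.
\item Let $V=F^n$, with first basis vector $e$. Put $G=\GL(V)$, $\g=\End(V)$ and $U=\g\oplus V$. We identify $U^*$ with $\g\oplus V^*$ by the trace form. The group $G$ acts on these spaces, and on functions by $(g\varphi)(u)=\varphi(g^{-1}u)$.
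\item Let $T$ be the diagonal torus and $K=\prod K_v$ the standard maximal compact subgroup. The measure on $G(\A)$ is fixed by the Iwasawa decomposition, with $K_v$ and $\mathcal O_v^\times$ of volume one.
\item For $z\in\A^N$, put $\|z\|=\prod_v\max(1,|z_1|_v,\dots,|z_N|_v)$. A Schwartz function is $O(\|z\|^{-A})$ for every $A$, and a polynomial map $P$ satisfies $\|P(z)\|\ll\|z\|^C$. For large $A$, the sum $\sum_{z\in F^N}\|z\|^{-A}$ converges, and so does $\int_{H(\A)}(\|g\|\|g^{-1}\|)^{-A}dg$ for an algebraic subgroup $H\subset G$ (see \cite[Appendix A]{BP}).
\end{itemize}

\begin{lemma}\label{lem:conv}
Let $H\subset G$ be an algebraic subgroup and $B\geq0$. If $\sigma$ is large, and $A$ is large in terms of $\sigma$, then
$\int_{H(\A)}\|g\|^B\|g^{-1}\|^{-A}|\det g|^{-\sigma}dg<\infty$.
\end{lemma}
\begin{proof}
An idele $t$ satisfies $\|t\|=|t|\,\|t^{-1}\|$. Cramer's rule therefore gives $\|g\|\ll|\det g|\,\|g^{-1}\|^C$, so the integrand is $O(\|g\|^{B-\sigma}\|g^{-1}\|^{C\sigma-A})$.
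\end{proof}

For a partition $\lambda$, we use the following notions.
\begin{itemize}
\item We identify $\lambda$ with the set of boxes $(i,j)$ with $i\geq 0$ and $0\leq j<\lambda_{i+1}$. The \textit{content} of $(i,j)$ is $i-j$. An \textit{edge} $\beta\to\alpha$ is a pair of boxes with $\alpha-\beta\in\{(1,0),(0,1)\}$.
\item For $\square=(i,j)$, the arm $a(\square)$ counts the boxes $(i,j')$ with $j'>j$, and the leg $l(\square)$ counts the boxes $(i',j)$ with $i'>i$. We put $h=a+l+1$. The contents of the hook of $\square$ form an interval of $h(\square)$ integers.
\item Put $t^{(i,j)}=t_1^it_2^j$, $Q=\sum_{\alpha\in\lambda}t^\alpha$ and $\bar Q=\sum_{\alpha\in\lambda}t^{-\alpha}$. The formula for the tangent character of the Hilbert scheme of the plane \cite{ES}, \cite[Chapter 5]{Nak} is the identity
\begin{equation}\label{eq:tangent}
\bar Q+t_1t_2Q-(1-t_1)(1-t_2)Q\bar Q=\sum_{\square\in\lambda}\big(t_1^{l+1}t_2^{-a}+t_1^{-l}t_2^{a+1}\big).
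\end{equation}
\end{itemize}

\section{Zeta integral for a polynomial}
Throughout, $\phi\in\cS(\g(\A))$ and $\Phi\in\cS(V(\A))$ are products of local functions. We define $\hat\phi$ by $\phi(X)=\int\hat\phi(Y)\psi(\tr XY)\,dY$, and we put $\varphi=\hat\phi\otimes\Phi\in\cS(U(\A))$.

\begin{definition}
For a monic $f\in F[t]$ of degree $n$, let $E_f=F[t]/(f)$. Let $X_f$ be the companion matrix of $f$, so that $e,X_fe,\dots,X_f^{n-1}e$ is the standard basis. We define
\[
Z_f(s)=\int_{G(\A)}\phi(g^{-1}X_fg)\,\Phi(g^{-1}e)\,|\det g|^{-s}dg.
\]
\end{definition}

\begin{proposition}\label{prop:Zf}
Let $f$ run over the separable monic polynomials of degree $n$.
\begin{enumerate}
\item The integrals $Z_f(s)$ and their sum converge absolutely for large $\Re s$. Each $Z_f$ continues holomorphically to $\mathbb C\setminus\{0,1\}$, and $\sum_fZ_f$ converges locally uniformly there.
\item We have $Z_f(s)=\zeta_{E_f}(s)B_f(s)$, with $B_f$ holomorphic for $\Re s>0$.
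\item If all $\phi_v$ and $\Phi_v$ are nonnegative, then either $B_f=0$ or $B_f(\sigma)>0$ for all $\sigma>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $(X,w)=g^{-1}(X_f,e)$, then $g^{-1}$ has columns $w,Xw,\dots,X^{n-1}w$, and $f$ is the characteristic polynomial of $X$. Thus $\phi(X)\Phi(w)\ll\|f\|^{-A}\|g^{-1}\|^{-A}$. By Lemma \ref{lem:conv}, for large $\sigma$ we obtain absolute convergence and
\begin{equation}\label{eq:bound}
Z_f(s)\ll_{A,\sigma}\|f\|^{-A}\qquad(\Re s=\sigma).
\end{equation}

Let $T_f$ be the centralizer of $X_f$, so that $T_f(\A)$ is the idele group of $E_f$. Then
\[
Z_f(s)=\int_{T_f(\A)\backslash G(\A)}\phi(g^{-1}X_fg)\int_{T_f(\A)}\Phi(g^{-1}te)|\det g^{-1}t|^{s}\,dt\,dg.
\]
The inner integral is a Tate integral for $E_f$. After multiplication by $s^n(s-1)^n$ it is entire, of polynomial growth in vertical strips, and of moderate growth in $g$. Since $X_f$ is semisimple, $\phi(g^{-1}X_fg)$ is compactly supported modulo $T_f$ in the finite adelic variable and rapidly decreasing in the archimedean one. This gives the continuation.

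By Tate's functional equation, $Z_f(1-s)$ is the integral $Z_f(s)$ formed with $\phi({}^tX)$ and the Fourier transform of $\Phi$. Hence \eqref{eq:bound} also holds for $\Re s=1-\sigma$. The Phragm\'en--Lindel\"of principle, applied to $e^{s^2}s^n(s-1)^nZ_f(s)$, now proves (1).

For almost all $v$, the local integral counts the fractional ideals containing the maximal order $\mathcal O_v[t]/(f)$, so it is the Euler factor of $\zeta_{E_f}$. The other local integrals converge absolutely for $\Re s>0$, as local Tate integrals do. This proves (2) and (3).
\end{proof}

\begin{definition}
The pair $(\phi,\Phi)$ is \textit{admissible} if the following conditions hold.
\begin{itemize}
\item[(C)] At some finite place $v_0$, for every $(X,w)$ in the support of $\phi_{v_0}\otimes\Phi_{v_0}$, the characteristic polynomial of $X$ is separable and $w$ is a cyclic vector for $X$.
\item[(N)] If $Y\in\g(F)$ has the same characteristic polynomial as an element of the support of $\hat\phi$, then $Y$ is nilpotent.
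\end{itemize}
\end{definition}

The group $G(F)$ acts freely on the cyclic pairs $(X,w)$, with orbit representatives $(X_f,e)$. By (C) and Poisson summation on $\g$, an admissible pair therefore satisfies
\begin{equation}\label{eq:start}
\sum_fZ_f(s)=\int_{G(F)\backslash G(\A)}\ \sum_{Y\in\g(F)}\ \sum_{0\neq w\in V(F)}(g\varphi)(Y,w)\,|\det g|^{-s}dg
\end{equation}
for large $\Re s$.

\section{Reformulation of the sum $\sum_fZ_f(s)$}
In this section $\Re s$ is large.

\subsection{Unfolding along the rows of a partition}
Let $\mu$ be a partition with $r$ rows and $|\mu|\leq n$. We label the first $|\mu|$ basis vectors as $e_{ij}$, with $(i,j)\in\mu$ in lexicographic order, so that $e_{00}=e$. Let $V_i$ be the span of row $i$, and let $V'$ be the span of the unlabelled basis vectors. Define
\[
x_\mu e_{ij}=e_{i+1,j},\qquad y_\mu e_{ij}=e_{i,j+1},\qquad x_\mu V'=y_\mu V'=0,
\]
where $e_{ij}=0$ for $(i,j)\notin\mu$. Let $P_\mu=M_\mu N_\mu$ be the block upper triangular group for the blocks $V_0,\dots,V_{r-1},V'$, and put $H_\mu=\GL(V')$.

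For $Y\in\mathfrak m_\mu(\A)$, and $X$ mapping each block to the next one, put
\[
\varphi^\mu(Y,X)=\int_{\mathfrak n_\mu(\A)}\varphi(Y+Z,e)\psi(\tr XZ)\,dZ.
\]
Let $u\in N_\mu(\A)$, and let $u_1$ be the part of $u$ that maps each block to the preceding one. A change of variables and Fourier inversion give
\begin{align}
(u\varphi)^\mu(Y,X)&=\psi(\tr u_1[Y,X])\,\varphi^\mu(Y,X),\label{eq:equiv}\\
(g\varphi)^\mu(Y,X)&=\Phi(g^{-1}e)\int_{\mathfrak p_\mu(\A)}\phi(g^{-1}(X+Z)g)\psi(-\tr YZ)\,dZ.\label{eq:inv}
\end{align}
The first formula holds for any Schwartz function on $U(\A)$.

\begin{definition}
For a partition $\lambda$ of $n$, we define
\[
Z_\lambda(s)=\int_{N_\lambda(\A)\backslash G(\A)}(g\varphi)^\lambda(y_\lambda,x_\lambda)\,|\det g|^{-s}dg.
\]
\end{definition}

\begin{proposition}\label{prop:unfold}
If $(\phi,\Phi)$ is admissible, then $\sum_fZ_f(s)=\sum_{\lambda\vdash n}Z_\lambda(s)$.
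\end{proposition}
\begin{proof}
For nonempty $\mu$, put
\[
A_\mu(g)=\sum_{Y',\eta}(g\varphi)^\mu(y_\mu+Y',x_\mu+\eta),\qquad
I_\mu=\int_{H_\mu(F)N_\mu(\A)\backslash G(\A)}A_\mu(g)|\det g|^{-s}dg.
\]
The sum runs over rational $Y'\in\End(V')$ and $\eta\in\Hom(V_{r-1},V')$ with $Y'\eta=\eta y_\mu$. It is left $N_\mu(\A)$-invariant by \eqref{eq:equiv}. Let $A_\emptyset$ and $I_\emptyset$ be the double sum and the integral in \eqref{eq:start}. If $|\mu|=n$, then $I_\mu=Z_\mu$. It thus suffices to prove, for $|\mu|<n$, that $I_\mu=\sum_\nu I_\nu$. Here $\nu$ runs over the partitions with $|\nu|\leq n$ obtained by adding one row to $\mu$.

\vspace{0.5em}\noindent\textbf{Part 1: Adding a row.}
Suppose first that $\mu\neq\emptyset$. If $\eta=0$, then every matrix $X+Z$ in \eqref{eq:inv} preserves the proper subspace $V_0+\dots+V_{r-1}$, which contains $e$. These terms vanish by (C). Otherwise $\eta$ is determined by the nonzero vector $w=\eta e_{r-1,0}$, subject only to $Y'^{\mu_r}w=0$. If $\mu=\emptyset$, we take $(Y',w)$ to be the pair $(Y,w)$ in \eqref{eq:start}.

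By (N), only nilpotent $Y'$ contribute. Let $k$ be minimal with $Y'^kw=0$, and let $\nu=(\mu,k)$. Write $V'=V_r\oplus V''$ according to the blocks of $\nu$, and put $N'=1+\Hom(V'',V_r)$. An element of $H_\mu(F)$ carries $w,\dots,Y'^{k-1}w$ to $e_{r0},\dots,e_{r,k-1}$, and the stabilizer of the latter tuple is $H_\nu N'$. Hence
\[
A_\mu(g)=\sum_\nu\ \sum_{\gamma\in H_\nu(F)N'(F)\backslash H_\mu(F)}D_\nu(\gamma g),
\]
where
\[
D_\nu(g)=\sum_{Y'',Z}(g\varphi)^\mu(y_\nu+Z+Y'',x_\nu)=\sum_{Y'',\eta'}(g\varphi)^\nu(y_\nu+Y'',x_\nu+\eta').
\]
Here $Y''\in\End(V'')$, $Z\in\Hom(V'',V_r)$ and $\eta'\in\Hom(V_r,V'')$ are rational and unrestricted. The second equality is Poisson summation in $Z$. By \eqref{eq:equiv}, left translation of $g$ by $1+Z\in N'(\A)$ multiplies the term $(Y'',\eta')$ by
\begin{equation}\label{eq:phase}
\psi\big(\tr Z(Y''\eta'-\eta'y_\nu)\big).
\end{equation}
The average of $D_\nu$ over $N'(F)\backslash N'(\A)$ is therefore $A_\nu$. This gives $I_\mu=\sum_\nu I_\nu$, provided that $D_\nu(g)|\det g|^{-s}$ is absolutely integrable modulo $H_\nu(F)N'(F)N_\mu(\A)$.

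\vspace{0.5em}\noindent\textbf{Part 2: Convergence.}
Write $g=(1+Z)mk'$, with $Z$ in a compact set, $k'\in K$ and $m=(m_1,m_2)\in M_\nu(\A)$, where $m_2\in H_\nu(\A)$. Let $\delta$ be the modulus character of $P_\nu$. Using \eqref{eq:phase} and Poisson summation in $Y''$, we obtain
\begin{equation}\label{eq:major}
|D_\nu(g)|\leq\delta(m)\sum_{X'',\eta'}\big|\Psi\big(m^{-1}\cdot(y_\nu,\,e,\,x_\nu,\,\eta',\,X''+\eta'Z)\big)\big|.
\end{equation}
Here $X''\in\End(V'')$ is rational, and $\Psi$ is the partial Fourier transform of $k'\varphi$ along $\mathfrak n_\nu\oplus\End(V'')$.

Consider a nonzero term, and let $R$ be the height of the argument of $\Psi$. By Fourier inversion and (C), the vector $e$ is cyclic at $v_0$ for some matrix $x_\nu+\eta'+X''+\eta'Z+Z_1$, where $Z_1$ has image in $V_0+\dots+V_r$. Thus the image of $\eta'$ generates $V''$ under $X''$.

Choose a basis of $V''$ consisting of vectors $X''^{b}\eta'e_{rj}$ and adapted to the filtration by $b$. Let $\beta\in H_\nu(F)$ be its matrix. Replacing $X''$ by $X''+\eta'Z$ changes $\beta$ into $\beta u$, where $u$ is adelic and upper unitriangular. Since $e_{ij}=x_\nu^iy_\nu^je$, the entries of $m_1^{-1}$ and of $m_2^{-1}\beta u$ are polynomials in the argument of $\Psi$. Moreover, $u$ is a rational matrix times an element of a fixed compact set. It follows that
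\[
\inf_{\gamma\in H_\nu(F)}\|(\gamma m)^{-1}\|\ll R^C.
\]
We also have $\|(X'',\eta')\|\ll(R\,\|m\|\|m^{-1}\|)^C$. So there is a constant $B$ such that, for all $A$, the sum in \eqref{eq:major} is
\[
\ll_A(\|m\|\|m^{-1}\|)^B\sup_\gamma\|(\gamma m)^{-1}\|^{-A}.
\]
The average of $|D_\nu|$ over $N'(F)\backslash N'(\A)$ is $H_\nu(F)$-invariant, so we may take $m$ to attain the infimum up to a factor $2$. This average is therefore
\[
\ll_A\delta(m)\sum_{\gamma\in H_\nu(F)}\|\gamma m\|^B\|(\gamma m)^{-1}\|^{B-A}.
\]
Lemma \ref{lem:conv} for $H=M_\nu$ completes the proof.
\end{proof}

\subsection{Deformation of the integral $Z_\lambda(s)$}
We fix $\lambda\vdash n$, and we no longer assume admissibility. Let $\UU=U\oplus U^*$, with the symplectic form $\omega((u,\xi),(u',\xi'))=\langle\xi,u'\rangle-\langle\xi',u\rangle$. Put
\[
p=(u_0,\xi_0)\in\UU,\qquad u_0=(y_\lambda,e),\qquad\xi_0=(x_\lambda,0).
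\]
Since $x_\lambda$ and $y_\lambda$ commute, we have
\begin{equation}\label{eq:moment}
\langle Z\xi_0,u_0\rangle=0\qquad(Z\in\g).
\end{equation}
In particular $\g p$ is isotropic. The map $Z\mapsto Zp$ is injective, because $e$ generates $V$ under $x_\lambda$ and $y_\lambda$.

For a subspace $L\subset U$ and $z=(u,\xi)\in\UU(\A)$, put
\[
\theta_L(\varphi;z)=\int_{u+L(\A)}\varphi(u')\psi(\langle\xi,u'\rangle)\,du'.
\]
If $g$ preserves $L(\A)$, and if $z'=(u',\xi')\in(L\oplus L^\perp)(\A)$, then
\begin{equation}\label{eq:theta}
\theta_L(g\varphi;z)=|\det(g|_L)|\,\theta_L(\varphi;g^{-1}z),\qquad\theta_L(\varphi;z+z')=\psi(\langle\xi',u\rangle)\,\theta_L(\varphi;z).
\end{equation}

We grade $\g$ and $\UU$ by monomials in $t_1,t_2$. The matrix unit $e_\beta\mapsto e_\alpha$ has degree $t^{\beta-\alpha}$ in $\g$, degree $t_2t^{\beta-\alpha}$ in $U$, and degree $t_1t^{\beta-\alpha}$ in $U^*$. The vectors $e_\alpha$ and $e_\alpha^*$ have degrees $t^{-\alpha}$ and $t_1t_2t^\alpha$. The action of $\g$ respects the grading, the point $p$ has degree $1$, and $\omega$ pairs only degrees whose product is $t_1t_2$.

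For $\tau\geq0$, we give $t_1^it_2^j$ the \textit{weight} $i+\tau(i-j)$. We call $\tau$ \textit{regular} if the weight $1/2$ occurs neither in $\g$ nor in $\UU$. All but finitely many $\tau$ are regular. For such $\tau$, put $L_\tau=U_{>1/2}$ and $N_\tau=1+\g_{>1/2}$, so that $L_\tau\oplus L_\tau^\perp=\UU_{>1/2}$.

If $Z\in\g_{>1/2}(\A)$, then $\langle(e^Z-1)\xi_0,u_0\rangle=0$. Indeed, the linear term vanishes by \eqref{eq:moment}, and the other terms have weight greater than $1$. By \eqref{eq:theta}, we may therefore define
\[
Z_\lambda^\tau(s)=\int_{N_\tau(\A)\backslash G(\A)}\theta_{L_\tau}(g\varphi;p)\,|\det g|^{-s}dg.
\]
Note that $Z_\lambda^0=Z_\lambda$.

\begin{proposition}\label{prop:deform}
The integral $Z^\tau_\lambda(s)$ converges absolutely, is continuous in $\varphi$, and does not depend on the regular value $\tau$.
\end{proposition}
\begin{proof}
\textbf{Part 1: Convergence.}
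After a small change of $\tau$, we may assume that it is irrational. Then $\g_{\geq0}$ is the Lie algebra of a Borel subgroup $B$, which normalizes $N_\tau$ and preserves $L_\tau$. Write $g=bk$ with $b\in B(\A)$ and $k\in K$.

The function $|\theta_{L_\tau}(k\varphi;\cdot)|$ is the absolute value of a Schwartz function on $(\UU/\UU_{>1/2})(\A)$. Hence $\theta_{L_\tau}(k\varphi;b^{-1}p)\ll\|b^{-1}z\|^{-A}$ for some $z\in p+\UU_{>1/2}(\A)$.

For $z=(Y,w,X,w^*)$, let $M(z)$ be the matrix $e_{ij}\mapsto X^iY^jw$. Then $M(b^{-1}z)=b^{-1}M(z)$. By the grading, $M(z)\in N_\tau(\A)$ when $z\in p+\UU_{>1/2}(\A)$. Consequently, for all $A$,
\[
\theta_{L_\tau}(k\varphi;b^{-1}p)\ll\sup_{u\in N_\tau(\A)}\|(ub)^{-1}\|^{-A}\ll\int_{N_\tau(\A)}\|(ub)^{-1}\|^{-A}du.
\]
Convergence and continuity now follow from \eqref{eq:theta} and Lemma \ref{lem:conv} for $H=B$.

\vspace{0.5em}\noindent\textbf{Part 2: Crossing a non-regular value $\tau_0$.}
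We take weights at $\tau_0$. Write $\g_{1/2}=\g^+\oplus\g^-$, according as the weight increases or decreases with $\tau$, and do the same for $U$ and $\UU$. On the two sides of $\tau_0$, the data are
\[
L^\pm=U_{>1/2}\oplus U^\pm,\qquad N^\pm=1+\g_{>1/2}+\g^\pm.
\]
Put $N_0=1+\g_{\geq1/2}$.

The left-hand side of \eqref{eq:tangent} is the character of $\UU$ minus $(1+t_1t_2)$ times that of $\g$. The monomials on the right have weights $l+1+\tau_0h\geq1$ and $-l-\tau_0h\leq0$. Since $\g$ is self-dual, it follows that $\dim\UU^-=\dim\g^-+\dim\g^+$. Now $\omega$ pairs $\UU^+$ perfectly with $\UU^-$, the space $\g p$ is isotropic, and $Z\mapsto Zp$ is injective. Therefore
\begin{equation}\label{eq:exact}
\{z\in\UU^-:\omega(\g^+p,z)=0\}=\g^-p.
\end{equation}

Poisson summation along $U^+$ gives
\[
\Theta(\varphi):=\sum_{u\in U_{1/2}(F)}\theta_{U_{>1/2}}(\varphi;p+u)=\sum_{z\in\UU^-(F)}\theta_{L^+}(\varphi;p+z).
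\]
Let $Z\in\g_{\geq1/2}$ have components $Z^\pm\in\g^\pm$, and replace $\varphi$ by $e^{-Z}\varphi$. If $Z$ is rational, then by \eqref{eq:theta} the term $z$ becomes the term $z+Z^-p$. If instead $e^Z\in N^+(\A)$, then the term $z$ is multiplied by
\[
\psi(\langle(e^Z-1)\xi,u\rangle)=\psi(\omega(Z^+p,z)),\qquad\text{where }(u,\xi)=p+z.
\]
For this equality, one term vanishes by \eqref{eq:moment}, and the other omitted terms have weight greater than $1$ for $\tau$ slightly above $\tau_0$.

By \eqref{eq:exact}, averaging over $N^+(F)\backslash N^+(\A)$ keeps exactly the terms with $z\in\g^-(F)p$. These form one free orbit of $N^+(F)\backslash N_0(F)$. Hence
\[
\int_{N_0(F)\backslash N_0(\A)}\Theta(u\varphi)\,du=\int_{N^+(\A)\backslash N_0(\A)}\theta_{L^+}(u\varphi;p)\,du.
\]
The same identity holds with the signs exchanged. We apply both to $g\varphi$ and integrate against $|\det g|^{-s}$ over $N_0(\A)\backslash G(\A)$. By Part 1 and Fubini's theorem, the two values of $Z_\lambda^\tau$ agree.
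\end{proof}

\section{Local factors of $Z_\lambda(s)$}
We now take $\tau>2n$ irrational. Then a weight exceeds $1/2$ if and only if it is positive, and $N_\tau$ is a maximal unipotent subgroup. Write $L=L_\tau$, and define integers $\rho_\alpha$ by
\[
\det(z|_L)/\det(z|_{\g_{>0}})=\prod_{\alpha\in\lambda}z_\alpha^{\rho_\alpha}\qquad(z\in T).
\]
By the Iwasawa decomposition and \eqref{eq:theta}, we have $Z_\lambda=\prod_vZ_{\lambda,v}$, where
\[
Z_{\lambda,v}(s)=\int_{K_v}\int_{T(F_v)}\theta_L(k\varphi_v;zp)\prod_\alpha|z_\alpha|_v^{s-\rho_\alpha}\,dz\,dk.
\]

\begin{lemma}\label{lem:rho}
The integer $\rho_\alpha$ depends only on the content $c$ of $\alpha$; we denote it by $\rho_c$. The sum of $\rho_c$ over the hook of $\square$ is $a(\square)$.
\end{lemma}
\begin{proof}
Let $\alpha=(i,j)$ and $c^+=\max(c,0)$. Let $A_c$ be the least $i'\geq c^+$ with $(i',i'-c)\notin\lambda$. If $d(\beta)$ denotes the weight of $t^\beta$, then
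\[
\rho_\alpha=1_{c<0}+\#\{\beta:0<d(\alpha)-d(\beta)\leq\tau\}-\#\{\beta:0<d(\beta)-d(\alpha)\leq\tau\}.
\]
The first set consists of the boxes $(i',j')$ of content $c$ with $i'<i$, and those of content $c-1$ with $i'\geq i$. It has $A_{c-1}-c^+$ elements. The second consists of those of content $c$ with $i'>i$, and those of content $c+1$ with $i'\leq i$. It has $A_c-(c+1)^+$ elements. Thus $\rho_\alpha=1+A_{c-1}-A_c$.

If the hook of $(i,j)$ has contents $c_1,\dots,c_2$, then $A_{c_1-1}=i$ and $A_{c_2}=i+l+1$. The sum over the hook is therefore $h-l-1=a$.
\end{proof}

Let $V^c$ be the span of the $e_\alpha$ of content $c$, and put
\[
M=\prod_c\GL(V^c),\qquad U_\lambda=V^0\oplus\bigoplus_c\Hom(V^c,V^{c-1}).
\]
Thus $U_\lambda$ is the part of $U$ on which the weight does not depend on $\tau$. Let $U^>$ and $\g^>$ be the parts on which the weight increases with $\tau$. Then $L=L_\lambda\oplus U^>$, where $L_\lambda=L\cap U_\lambda$. For $\Psi\in\cS(U_\lambda(F_v))$ and $\sigma=(\sigma_c)$, put
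\[
J_\lambda(\Psi,\sigma)=\int_{K_v\cap M}\int_{T(F_v)}\theta_{L_\lambda}(k\Psi;zp)\prod_\alpha|z_\alpha|_v^{\sigma_{c(\alpha)}}\,dz\,dk,
\]
where $c(\alpha)$ is the content of $\alpha$. The function $\theta_{L_\lambda}(k\Psi;zp)$ is a Schwartz function of $z_{00}$ and of the ratios $z_\alpha/z_\beta$ along the edges. Using the edges of a spanning tree as coordinates, we see that the integral converges when all $\Re\sigma_c>0$. We have
\begin{equation}\label{eq:ZJ}
Z_{\lambda,v}(s)=J_\lambda\big(\Psi_v,(s-\rho_c)_c\big),\qquad\Psi_v(u)=\int_{K_v}\int_{U^>(F_v)}(k\varphi_v)(u+u')\,du'\,dk.
\end{equation}
We write $\sigma(\square)$ for the sum of $\sigma_c$ over the hook of $\square$.

Both cases below are proved by removing a corner of $\lambda$. Let $c$ be its content, and let $\lambda'$ be the remaining partition. Let $\alpha_1,\dots,\alpha_d$ be the boxes of content $c$ in increasing order, so that $\alpha_d$ is the corner. The boxes of content $c\pm1$ are then the following:
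\begin{equation}\label{eq:neighbours}
\begin{gathered}
\text{two boxes between $\alpha_k$ and $\alpha_{k+1}$, for each $k<d$;}\\
\text{one predecessor of $\alpha_1$, if $c\neq0$.}
\end{gathered}
\end{equation}

\subsection{The case of the standard function}
At a finite place, the next formula is Gansner's form of the Hillman--Grassl identity \cite{Gan}. For the archimedean analogue, see \cite{NZ}.

\begin{proposition}\label{prop:standard}
Suppose that $v$ is archimedean or that $\psi_v$ is unramified, and let $\Psi^0$ be the standard function. Then $J_\lambda(\Psi^0,\sigma)=\prod_\square\zeta_v(\sigma(\square))$, up to a positive constant which is $1$ for finite $v$.
\end{proposition}
\begin{proof}
Suppose that $v$ is archimedean, and put $r_\alpha=z_\alpha\bar z_\alpha$. Then
\[
\theta_{L_\lambda}(\Psi^0;zp)=\exp(-\pi[F_v:\R]\,\mathcal E_\lambda),\qquad\mathcal E_\lambda=r_{00}+\sum_{\beta\to\alpha}r_\alpha/r_\beta.
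\]
Write $r_k=r_{\alpha_k}$. The terms of $\mathcal E_\lambda$ involving these variables are $\sum_{k\leq d}P_kr_k+\sum_{k<d}R_k/r_k$, where
\[
P_k=\sum_{\beta\to\alpha_k}r_\beta^{-1},\qquad R_k=\sum_{\alpha_k\to\beta}r_\beta,
\]
except that $P_1=1$ if $c=0$. We substitute $r_k=R_k/(P_kr_k')$ for $k<d$, and $r_d=r/P_d$. This preserves the multiplicative measure, and it gives $\mathcal E_\lambda=r+\mathcal E_{\lambda'}$ in the new variables.

The quotient $R_k/P_{k+1}$ is the product of $r_\beta$ over the two boxes between $\alpha_k$ and $\alpha_{k+1}$. By \eqref{eq:neighbours},
\[
r_1\cdots r_d=\frac{r}{r_1'\cdots r_{d-1}'}\prod_{c(\beta)=c\pm1}r_\beta.
\]
Up to a constant, we obtain $J_\lambda(\Psi^0,\sigma)=\zeta_v(\sigma_c)J_{\lambda'}(\Psi^0,\sigma')$. Here $\sigma'_c=-\sigma_c$, $\sigma'_{c\pm1}=\sigma_{c\pm1}+\sigma_c$, and the other parameters are unchanged.

If $\square\in\lambda'$ lies in the row or the column of the corner, then removing the corner removes the endpoint $c$ from the contents of its hook. Every other hook contains all or none of $c-1,c,c+1$. In both cases $\sigma'(\square)$, formed in $\lambda'$, equals $\sigma(\square)$. The formula follows by induction.

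For finite $v$, put $r_\alpha=|z_\alpha|_v$ and replace each sum in $\mathcal E_\lambda$, $P_k$ and $R_k$ by a maximum. Then $\theta_{L_\lambda}(\Psi^0;zp)$ is the indicator function of $\mathcal E_\lambda\leq1$, and the same substitution applies.
\end{proof}

\subsection{The case of an arbitrary function at a finite place}
Let $v$ be finite, with residue field of order $q$. In this subsection all spaces and groups are taken over $F_v$.

\begin{lemma}\label{lem:castling}
Let $\chi$ run over the unramified characters of $M$.
\begin{enumerate}
\item For generic $\chi$, we have $\dim\Hom_M(\cS(U_\lambda),\chi)\leq1$.
\item Near any given character, there is a holomorphic family of functionals $\mathcal F_\chi\in\Hom_M(\cS(U_\lambda),\chi)$ with $\mathcal F_\chi(\Psi^0)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $|\lambda|$, the empty case being trivial. We twist the actions on all Schwartz spaces to make them unitary. Partial Fourier transforms for an unramified additive character are then equivariant, and they preserve standard functions.

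Let $W=V^{c-1}\oplus V^{c+1}$, with an additional summand $F_v$ if $c=0$. By \eqref{eq:neighbours}, $\dim W=2d-1$. Put $\cS_b=\cS(\Hom(F_v^b,W))\cong\cS(\Hom(W,F_v^b))$. Then
\[
\cS(U_\lambda)\cong\cS_d\otimes\cS(U_1),\qquad\cS(U_{\lambda'})\cong\cS_{d-1}\otimes\cS(U_1),
\]
where $U_1$ collects the summands not involving $V^c$. The groups acting are $\GL_d\times M_1$ and $\GL_{d-1}\times M_1$, where $M_1=\prod_{c'\neq c}\GL(V^{c'})$.

Let $b\in\{d-1,d\}$, and let $A_0:F_v^b\to W$ be a coordinate embedding. For $g\in\GL(W)$, the Godement--Jacquet integral \cite{GJ}
\[
|\det g|^{-b/2}\int_{\GL_b}\Psi(g^{-1}A_0h)\,|\det h|^{z+d-1/2}dh
\]
converges for $\Re z>-1/2$. This integral and its analogue on $\Hom(W,F_v^b)$ give maps to normalized induced representations of $\GL(W)$,
\begin{equation}\label{eq:GJ}
\cS_b\to|{\det}_b|^z\times1_{2d-1-b},\qquad\cS_b\to1_{2d-1-b}\times|{\det}_b|^{-z}.
\end{equation}
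They transform under $\GL_b$ by $|\det|^{-z}$ and $|\det|^z$, respectively. Each map has three properties.
\begin{itemize}
\item It sends the standard function to a product of local zeta values, hence to a nonzero multiple of the spherical vector.
\item It has a linear section, given by $\GL_b(\mathcal O_v)$-invariant functions supported on the integral matrices of full rank over the residue field. In the compact picture this section does not depend on $z$.
\item For all but finitely many $q^z$, it identifies the target with the twisted $\GL_b$-coinvariants. Indeed, the stabilizer of a matrix of rank $b'<b$ contains $\GL_{b-b'}$, so this stratum has nonzero coinvariants for at most one value of $q^z$.
\end{itemize}

The first target in \eqref{eq:GJ} for $b=d$ is the second target for $b=d-1$, twisted by $|\det_W|^z$. Likewise, the second target for $b=d$ is the first for $b=d-1$, twisted by $|\det_W|^{-z}$. We associate
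\[
\chi=|\det|^{z}\otimes\chi_1\qquad\text{with}\qquad\chi'=|\det|^{-z}\otimes\chi_1|{\det}_W|^{z}.
\]
Near any $\chi$, at least one of the two pairs of maps converges. For generic $\chi$, it identifies the $\chi$-equivariant functionals for $\lambda$ with the $\chi'$-equivariant functionals for $\lambda'$. This proves (1).

For (2), we compose the map for $b=d$, the section for $b=d-1$, and the family $\mathcal F_{\chi'}$ for $\lambda'$. The result is holomorphic. It is equivariant for generic $\chi$, and hence for all nearby $\chi$. Its value at $\Psi^0$ is the quotient of the two nonzero multiples above, so we may normalize it to be $1$.
\end{proof}

\begin{proposition}\label{prop:entire}
For every $\Psi\in\cS(U_\lambda(F_v))$, the quotient $J_\lambda(\Psi,\sigma)/\prod_\square\zeta_v(\sigma(\square))$ is entire in $\sigma$.
\end{proposition}
\begin{proof}
Changing $\psi_v$ rescales $x_\lambda$ and the measures, and an element of $T$ fixing $u_0$ undoes the rescaling of $x_\lambda$. So we may assume that $\psi_v$ is unramified.

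After averaging over $K_v\cap M$, the function $\theta_{L_\lambda}(\Psi;zp)$ depends only on the valuations of the $z_\alpha$. It is a finite linear combination of indicator functions of rational polyhedra in these valuations. Hence $J_\lambda(\Psi,\sigma)$ is rational in the $q^{-\sigma_c}$.

The spaces $U^>$ and $\g^>$ are $M$-stable. By Lemma \ref{lem:rho}, the quotient of $|\det(z|_{L_\lambda})|$ by the modulus character of the Borel subgroup $T(N_\tau\cap M)$ therefore extends to a character of $M$. Thus
\[
J_\lambda(\Psi,\sigma)=\int_{(N_\tau\cap M)\backslash M}\theta_{L_\lambda}(m\Psi;p)\,\chi_\sigma(m)^{-1}dm,
\]
where $\chi_\sigma$ is $\prod_c|\det m_c|^{\sigma_c}$ times a fixed unramified character. So $J_\lambda(\cdot,\sigma)$ is $\chi_\sigma$-equivariant, and it remains so after continuation. By Lemma \ref{lem:castling}, near any point we have $J_\lambda(\Psi,\sigma)=J_\lambda(\Psi^0,\sigma)\mathcal F_{\chi_\sigma}(\Psi)$. Proposition \ref{prop:standard} completes the proof.
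\end{proof}

\subsection{The summation formula}
Put $\kappa_\lambda(s)=\sum_{(i,j)\in\lambda}\big(is+j(1-s)\big)$.

\begin{lemma}\label{lem:dilate}
Let $t$ be an idele. Replacing $\hat\phi(Y)$ by $\hat\phi(tY)$ multiplies $Z_\lambda(s)$ by $|t|^{\kappa_\lambda(s)-\binom n2}$.
\end{lemma}
\begin{proof}
The function $(g\varphi)^\lambda(y_\lambda,x_\lambda)$ becomes $|t|^{-\dim\mathfrak n_\lambda}(g\varphi)^\lambda(ty_\lambda,t^{-1}x_\lambda)$. The diagonal matrix $m$ with entries $t^{j-i}$ fixes $e$ and conjugates $(y_\lambda,x_\lambda)$ to $(ty_\lambda,t^{-1}x_\lambda)$. Under $g\mapsto mg$, the two modulus factors cancel and $|\det m|^{-s}$ remains. Finally, $\dim\mathfrak n_\lambda=\binom n2-\sum_{(i,j)}j$.
\end{proof}

\begin{theorem}\label{thm:formula}
Suppose that, at each archimedean place, $\Phi_v$ is standard and $\hat\phi_v(Y)=H_v(|Y|)$ depends only on the Euclidean norm of $Y$. Then
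\[
Z_\lambda(s)=C_\lambda(s)\prod_{\square\in\lambda}\Lambda_F\big(h(\square)s-a(\square)\big),
\]
with $C_\lambda$ entire. If moreover $(\phi,\Phi)$ is admissible, then \eqref{intro:formula} holds as an identity of meromorphic functions.
\end{theorem}
\begin{proof}
If the archimedean $\hat\phi_v$ are standard, the first assertion follows from \eqref{eq:ZJ}, Lemma \ref{lem:rho}, and Propositions \ref{prop:standard} and \ref{prop:entire}.

Now vary one archimedean component, with $\Re s$ large, and put $D=[F_v:\R]\big(\binom n2-\kappa_\lambda(s)\big)$. Both $Z_\lambda(s)$ and
\begin{equation}\label{eq:mellin}
\frac1{\Gamma(D/2)}\int_0^\infty H_v(r)\,r^{D}\,\frac{dr}r
\end{equation}
are continuous functionals on radial Schwartz functions, the second being continued to an entire function of $D$. By Lemma \ref{lem:dilate}, they have the same homogeneity. The dilates of the standard function span a dense subspace of the radial functions, and \eqref{eq:mellin} never vanishes on the standard function. So replacing the standard function by $\hat\phi_v$ multiplies $Z_\lambda(s)$ by \eqref{eq:mellin} times a nowhere vanishing entire function. This proves the first assertion.

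The second follows from Propositions \ref{prop:Zf} and \ref{prop:unfold}.
\end{proof}

\section{Order of vanishing of Dedekind zeta functions}
We now prove the main theorem, using the following test functions. Let $S$ be a nonempty finite set of finite places. For $v\in S$, let $f_v\in F_v[t]$ be monic and separable of degree $n$.
\begin{itemize}
\item For $v\in S$, let $\phi_v$ and $\Phi_v$ be the indicator functions of small compact open neighbourhoods of $X_{f_v}$ and $e$. Then (C) holds. By Krasner's lemma, $Z_f\neq0$ implies $E_f\otimes F_v\cong F_v[t]/(f_v)$.
\item For the other finite $v$, let $\phi_v$ and $\Phi_v$ be standard.
\item For archimedean $v$, let $\Phi_v$ be standard and $\hat\phi_v(Y)=H_v(t|Y|)$, where $H_v(|Y|)$ is smooth and compactly supported, and $t>0$.
\end{itemize}
For large $t$, condition (N) holds. Indeed, the non-leading coefficients of the characteristic polynomial of $Y$ lie in a fixed fractional ideal and are small at every archimedean place, so they vanish. Thus Theorem \ref{thm:formula} applies.

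\subsection{The upper bound for infinitely many extensions}
\begin{theorem}\label{thm:upper}
Let $0<\Re s_0<1$. Prescribe an \'etale $F_v$-algebra of degree $n\geq 2$ at each of finitely many finite places $v$. Then infinitely many $S_n$-extensions $E/F$ have these completions and satisfy $\ord_{s_0}\zeta_E\leq\ord_{s_0}\zeta_F$.
\end{theorem}
\begin{proof}
By the functional equation, we may assume that $\Re s_0\geq1/2$. It suffices to find one extension, since any finite list of fields is excluded by prescribing ramification at a new place.

Choose the $f_v$ to define the given algebras. We enlarge $S$ so that it contains the places ramified over $\Q$. We also add three places with unramified algebras of types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. Then $E_f/F$ is an $S_n$-extension with the required completions whenever $Z_f\neq0$. Put $m=\ord_{s_0}\zeta_F$.

Let $\lambda_0=(1,\dots,1)$, so that $y_{\lambda_0}=0$. For $v\in S$, formula \eqref{eq:inv} expresses the factor at $v$ of the integral defining $Z_{\lambda_0}$ as the integral of a nonnegative, nonzero function against $|\det g|^{-s}$. On its support, $g^{-1}$ has the same determinant as $(w,Xw,\dots,X^{n-1}w)$, where $(X,w)$ is close to $(X_{f_v},e)$. So $|\det g|_v=1$ there, and this factor is a positive constant. Since $\Re s_0<1$, we can choose each $H_v$ so that \eqref{eq:mellin} for $\lambda_0$ is nonzero at $s_0$. Then
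\begin{equation}\label{eq:column}
\ord_{s_0}Z_{\lambda_0}=\ord_{s_0}\prod_{j=1}^n\Lambda_F(js)=\begin{cases}m&\text{if }s_0\neq1/2;\\ m-1&\text{if }s_0=1/2.\end{cases}
\end{equation}

Suppose that $\ord_{s_0}\zeta_{E_f}>m$ whenever $Z_f\neq0$, for every large $t$. By Proposition \ref{prop:Zf} and Lemma \ref{lem:dilate}, the function $\sum_\lambda R^{\kappa_\lambda(s)}Z_\lambda(s)$ then has order greater than $m$ at $s_0$ for all large real $R$. Here $Z_\lambda$ is formed with $t=1$, and $R=t^{[F:\Q]}$. Its Laurent coefficients are linear combinations of the functions $R^{\kappa_\lambda(s_0)}(\log R)^k$. By linear independence, the partial sum over the $\lambda$ with $\kappa_\lambda(s_0)=\kappa_{\lambda_0}(s_0)$ also has order greater than $m$.

We have
\[
\Re\kappa_\lambda(s_0)\leq\Re s_0\sum_{(i,j)\in\lambda}(i+j)\leq\binom n2\Re s_0=\Re\kappa_{\lambda_0}(s_0).
\]
The second inequality is strict unless $\lambda$ is a single row or a single column. Also $\kappa_{(n)}(s)=\binom n2(1-s)$. If $s_0\neq1/2$, the partial sum therefore has the single term $\lambda_0$, contrary to \eqref{eq:column}.

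If $s_0=1/2$, we find that $R^{n(n-1)(s-1/2)}Z_{\lambda_0}(s)+Z_{(n)}(s)$ has order greater than $m$. Subtracting the expressions for two values of $R$ gives $\ord_{1/2}Z_{\lambda_0}\geq m$, again contrary to \eqref{eq:column}.
\end{proof}

\subsection{The lower bound for every extension}
At $s=1/2$, the argument $hs-a$ equals $(l-a+1)/2$. Thus a box with $l=a$ contributes the central zero of $\Lambda_F$, and a box with $|l-a|=1$ contributes a simple pole. The other boxes contribute holomorphic factors. The next lemma compares the numbers of boxes of the first two kinds.

\begin{lemma}\label{lem:count}
For a nonempty partition, let $n_0$ and $n_1$ be the numbers of boxes with $l=a$ and with $|l-a|=1$, respectively. Then $n_1\leq2n_0-1$.
\end{lemma}
\begin{proof}
Put $t_1=t_2=t$ in \eqref{eq:tangent}, and write $D=(1-t)Q=\sum_{k\in\mathbb Z}b_kt^k$. After division by $t$, we obtain
\[
tQ+t^{-1}\bar Q+D\bar D=\sum_\square(t^{l-a}+t^{a-l}).
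\]
The coefficients of $1$ and $t$ give $2n_0=\sum b_k^2$ and $n_1=1+\sum b_kb_{k+1}$. Hence
\[
2n_0-n_1=\tfrac12\sum_k(b_k-b_{k+1})^2-1.
\]
The sequence $b_k$ has finite support, $b_0=1$, and $\sum b_k=0$. So it takes a negative integer value, and $\sum|b_k-b_{k+1}|\geq4$. The lemma follows.
\end{proof}

\begin{theorem}\label{thm:lower}
Suppose that $\zeta_E$ has no zero in $(1/2,1)$ whenever $[E:F]\leq n$. Then $\ord_{1/2}\zeta_E\geq\ord_{1/2}\zeta_F$ whenever $[E:F]\leq n$.
\end{theorem}
\begin{proof}
Put $m=\ord_{1/2}\zeta_F$. Since $m$ is even, we may assume that $m\geq2$. By induction on $n$, we may assume the assertion in all degrees less than $n$. Suppose that $E/F$ has degree $n$ and that $\ord_{1/2}\zeta_E<m$. This order is even, so it is at most $m-2$.

Let $f_0$ be the minimal polynomial of an integral generator of $E/F$. We take $S=\{v_0\}$ and $f_{v_0}=f_0$. At each archimedean place, we take $H_v(|Y|)$ to be the convolution square of a nonzero, nonnegative, radial function in $C_c^\infty(\g(F_v))$. Then $\phi_v\geq0$, and $\phi_v(X_{f_0})>0$ for large $t$. Thus Proposition \ref{prop:Zf}(3) applies, and $Z_{f_0}\neq0$.

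Whenever $Z_f\neq0$, we have $\ord_{1/2}Z_f=\ord_{1/2}\zeta_{E_f}$. Let $k\leq m-2$ be the least of these orders. If $f$ is reducible, then its order is at least $2m$ by the induction hypothesis. If $f$ is irreducible, then $\zeta_{E_f}(\sigma)\to-\infty$ as $\sigma\to1^-$, so $\zeta_{E_f}$ is negative on $(1/2,1)$.

The coefficient of $(s-1/2)^k$ in $Z_f$ is therefore nonpositive for every $f$, and it is negative for some $f$. By the locally uniform convergence in Proposition \ref{prop:Zf},
\[
\ord_{1/2}\sum_fZ_f=k\leq m-2.
\]
On the other hand, Lemma \ref{lem:count} implies $n_0\geq1$ and, with Theorem \ref{thm:formula},
\[
\ord_{1/2}Z_\lambda\geq n_0m-n_1\geq m-1+(n_0-1)(m-2)\geq m-1
\]
for every $\lambda\vdash n$. This contradicts \eqref{intro:formula} and completes the proof.
\end{proof}

\end{document}
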